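\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,geometry}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\nn}{\mathbf n}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\title[Random homogenization of geometric equations]{Random homogenization of geometric Hamilton-Jacobi equations in 2d without convexity or coercivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that planar fronts with normal velocity $-\ep\nu\kappa+f+a(\nn,x/\ep,\omega)$ homogenize in every bounded, Lipschitz, statistically isotropic medium with finite range of dependence. No convexity, coercivity, sign, smallness or ballisticity condition is imposed. The result holds for all but countably many forces $f$, and for every force if $\nu=0$. In particular it covers curvature flow through arbitrarily strong and dense obstacles, at forces arbitrarily close to the onset of ballistic motion. In every dimension, we also homogenize mean curvature flow with positive forcing among Poisson obstacles, for all but countably many forces and without the Lions-Souganidis condition.
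\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Consider a set whose boundary moves with outward velocity
\[
V=-\ep\nu\kappa+f+a(\nn,x/\ep,\omega).
\]
Here $\nn$ is the outer normal, $\kappa$ is the sum of the principal curvatures, $\nu\geq0$ is a constant, $f\in\RR$ is an applied force and $a$ is a random field. The level-set equation of this motion is
\begin{equation}\label{main}
\begin{cases}
u^\ep_t=\ep\nu\tr\big[(I-\nn\otimes\nn)D^2u^\ep\big]+\big(f+a(\nn,\frac x\ep,\omega)\big)|Du^\ep| & \text{in }\RR^d\times(0,\infty)\\
u^\ep(\cdot,0)=g\in BUC(\RR^d)
\end{cases}
\end{equation}
with $\nn=-Du^\ep/|Du^\ep|$. If $a=a(x,\omega)$, this is mean curvature flow through random obstacles. If $a=W(x,\omega)\cdot\nn$, it is the G-equation, with or without curvature, in a possibly compressible flow $W$. In general the first-order term is an arbitrary Lipschitz Hamiltonian that is positively homogeneous of degree one. The question is whether $u^\ep$ has a deterministic limit as $\ep\to0$.

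Coercive convex first-order equations were homogenized by Souganidis \cite{S} and Rezakhanlou-Tarver \cite{RT}. In one dimension, Armstrong-Tran-Yu \cite{ATY} and Gao \cite{G} removed convexity, so that coercivity is the only structural hypothesis left. Ziliotto \cite{Z} showed that in two dimensions ergodicity is no longer enough. Some non-coercive first-order motions can be treated through a control formula \cite{CS,CST}.

With curvature, even $f+a>0$ gives no uniform gradient bound. Lions-Souganidis \cite{LS} found a condition that does. For $\nu=1$ and $a=a(x)$ it reads
\begin{equation}\label{LS}
\inf\big[(f+a)^2-(d-1)|Da|\big]>0 .
\end{equation}
Under it, Armstrong-Cardaliaguet \cite{AC} proved homogenization in media with finite range of dependence. For positive periodic forcing without \eqref{LS}, Caffarelli-Monneau \cite{CM} proved homogenization for $d=2$ and gave a counterexample for $d\geq3$. Gao-Kim \cite{GK} described the obstruction: a front has a head speed and a tail speed, and long fingers form when they differ. Feldman \cite{F} obtained the speed of flat fronts for positive random forcing in $d=2$.

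If $f+a$ changes sign, obstacles can stop the front; see \cite{CLS,DKY} for periodic media. Recently Fischer-Ingmanns \cite{FI1,FI2} proved quantitative homogenization in a ballistic regime with random obstacles, and gave a sufficient criterion for ballistic motion.

The aim of this paper is to prove homogenization without assuming anything about the regime. We know of no earlier result of this kind for $\nu>0$.

\subsection{Assumptions and main results}
The field $a$ is defined on $\mathbf S^{d-1}\times\RR^d\times\Omega$.

\textbf{(A1)} Stationary and Isotropic: for every rotation $Q$ and every $z\in\RR^d$, the field $a(Q\nn,Qx+z)$ has the same law as $a(\nn,x)$.

\textbf{(A2)} Finite Range: the restrictions of $a$ to $x\in U$ and to $x\in U'$ are independent if $\dist(U,U')\geq1$.

\textbf{(A3)} Bounded and Lipschitz: $|a|\leq L$ and $|a(\nn,x)-a(\nn',y)|\leq L(|\nn-\nn'|+|x-y|)$.

\medskip
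A moving front leaves holes behind it, since it never enters a sufficiently large ball on which $f+a\leq-1$. So $u^\ep$ itself need not converge uniformly. We fill the holes of vanishing size by setting
\[
\mathcal H_\ep u(x,t):=\sup\Big\{\min_{\partial U}u(\cdot,t):\ U\text{ open},\ x\in U,\ \diam U<\sqrt\ep\Big\}.
\]
Note that $u(x,t)\leq\mathcal H_\ep u(x,t)\leq\sup_{B_{\sqrt\ep}(x)}u(\cdot,t)$.

\begin{theorem}\label{T1}
Let $d=2$ and assume \textbf{(A1)-(A3)}. There is a nondecreasing function $v:\RR\to\RR$ with the following property. Let $f$ be a continuity point of $v$, or any real number if $\nu=0$. Let $\overline u$ solve
\begin{equation}\label{eff}
\overline u_t=v(f)|D\overline u|,\qquad \overline u(\cdot,0)=g .
\end{equation}
Then almost surely, for every $g\in BUC(\RR^2)$, locally uniformly in $\RR^2\times[0,\infty)$:

$(1)$ if $v(f)>0$, then $\mathcal H_\ep u^\ep\to\overline u$;

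$(2)$ if $v(f)=0$, then $u^\ep\to g$;

$(3)$ if $v(f)<0$, then $-\mathcal H_\ep(-u^\ep)\to\overline u$.
\end{theorem}

Thus, at these forces, the head and the tail of a front move at the same speed. If any part of the front advances ballistically, all of it does.

In higher dimensions we use one more assumption.

\textbf{(A4)} Poisson Obstacles: $a(\cdot,x)$ is a function of the points of a homogeneous Poisson process in $B_{1/2}(x)$. This function commutes with rigid motions and does not increase when points are added.

An example is $a(x)=-\max_i\phi(|x-x_i|)$, with $\phi\geq0$ Lipschitz and supported in $[0,\frac12)$. The intensity and the steepness of $\phi$ are arbitrary.

\begin{theorem}\label{T2}
Let $d\geq2$, $\nu>0$ and assume \textbf{(A1)-(A4)}. For all but countably many $f>-\inf a$ there is $v(f)>0$ such that almost surely, for every $g\in BUC(\RR^d)$, $u^\ep$ converges locally uniformly to the solution of \eqref{eff}.
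\end{theorem}

So the fingers of the periodic counterexample \cite{CM} do not persist in these media.

\begin{remark}
We obtain no rate of convergence, and we do not prove that $v$ is continuous. Anisotropic laws, and sign-changing forcing in $d\geq3$, are not covered.
\end{remark}

\subsection{Main difficulty and main idea}
There is no control formula and no uniform gradient bound. Upper bounds can still be iterated, since the moving set may be replaced by a half-space that contains it. This defines a head speed $c(f)$. Finite-size arguments of this kind appear in \cite{BT,BHT}. Lower bounds cannot be iterated in this way, because the head may consist of thin, widely separated fingers.

The first step is to straighten the fingers. We follow a head point backward in time along a connected set. On large scales this gives a Lipschitz path, which has a tangent. Independence along the tangent shows that, at suitable scales, a straight finger arrives at any prescribed point at almost full speed, with probability close to one (Section \ref{S4}).

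The second step turns fingers into a solid front (Section \ref{S5}). In the plane a straight finger separates its two sides, and so it acts on either side as a half-plane would. It therefore sends out side branches, which join it to the next finger and enclose the region between them. In a Poisson medium, a finger must instead cross a region without obstacles, where it thickens. The counting used there is of the type found in pattern theorems \cite{K}.

We make the motion local by giving up a little force. This is a localized avoidance principle; compare \cite{I,AC,F,FI1}. It is the source of the exceptional forces.

\section{Preliminaries}\label{S2}

We take $\ep=1$ until Section \ref{final}. Forces range over a fixed bounded interval. We identify $\omega$ with $a(\cdot,\cdot,\omega)$, so that $\Omega$ is a compact metric space for locally uniform convergence.

\subsection{Flows of sets}
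For a bounded Lipschitz forcing $b(\nn,x)$, consider
\begin{equation}\label{eq}
u_t=\nu\tr\big[(I-\nn\otimes\nn)D^2u\big]+b(\nn,x)|Du| .
\end{equation}
A relatively closed space-time set $E=(E_t)$ is a \emph{subflow} if its indicator is a viscosity subsolution. A relatively open set $O=(O_t)$ is a \emph{superflow} if its indicator is a supersolution. The words ``at force $f$'' mean that $b=f+a$.

We use the following standard facts \cite{BSS,GGIS,Gi}. The last two follow by testing with spheres.

\textbf{(F1)} For $g\in BUC(\RR^d)$, \eqref{eq} has a unique bounded continuous solution $u$, and $u$ depends continuously on $b$. It lies above every bounded upper semicontinuous subsolution that starts below $g$, and symmetrically for supersolutions. Each $\{u\geq\lambda\}$ is a subflow and each $\{u>\lambda\}$ is a superflow.

\textbf{(F2)} A subflow in $B_R(x)$ that is empty at time $0$ does not contain $x$ at time $t$ if $R\geq C_0(t+\sqrt t)$. Here $C_0$ depends on $d$, $\nu$ and $\sup|b|$.

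\textbf{(F3)} If $b\geq b_0>0$, $R\geq R_0:=2\nu d/b_0$, and a superflow contains $B_R$ at time $0$, then it contains $B_{R+b_0t/2}$ at time $t$.

\begin{definition}[Held flow]
Let $K$ be a closed half-space, or a closed ball of radius at least $2$. Let $\chi$ be a fixed nonincreasing Lipschitz function of $\dist(x,K)$, equal to $1$ up to distance $\frac12$ and to $0$ from distance $1$ on. Solve \eqref{eq} with
\[
b=(1-\chi)(f+a)+\chi\max\{f+a,\nu d+1\}.
\]
As initial datum take the signed distance to $\partial K$, positive in $K$ and truncated at $\pm\frac14$. Put
\[
E^f_t(K):=\{u(\cdot,t)\geq0\},\qquad O^f_t(K):=\{u(\cdot,t)>0\}.
\]
\end{definition}

The initial datum is a subsolution, so these sets are nondecreasing in $t$. They are also nondecreasing in $K$, $f$ and $a$. At force $f$, $O^f(K)$ is a superflow everywhere, and $E^f(K)$ is a subflow at distance greater than $1$ from $K$.

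\begin{notation}
For $|e|=1$ let $H(x,e,h):=\{y:(y-x)\cdot e\leq-h\}$. A superflow is \emph{$\ell$-filled} if $O_t$ contains every open set $U$, compactly contained in the domain, with $\diam U<\ell$ and $\partial U\subset O_t$.
\end{notation}

We also need an elementary topological fact.

\textbf{(T)} A compact component of a closed set $Y\subset\RR^d$ has arbitrarily small open neighborhoods whose boundaries miss $Y$.

\begin{lemma}\label{fill}
Let $O$ be a nondecreasing superflow in $\RR^d$. Let $\widehat O_t$ be the union of $O_t$ with all components of its complement of diameter less than $\ell$. Then $\widehat O$ is a nondecreasing $\ell$-filled superflow. Moreover $\widehat O_t$ is the union of the open sets $U$ with $\diam U<\ell$ and $\partial U\subset O_t$.
\end{lemma}

\begin{proof}
The last assertion follows from (T). If $\partial U\subset O_{t_0}$, then $O\cup(U\times(t_0,\infty))$ is a superflow. Indeed, near any point outside this set, it agrees with $O$ at all earlier times, and the parabolic supersolution inequality only needs the test function to touch at earlier times. Repeating this operation and taking an increasing union shows that $\widehat O$ is a superflow.

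Finally let $\diam U<\ell$ and $y\in U\setminus\widehat O_t$. The component of $y$ in the complement of $O_t$ has diameter at least $\ell$. So it meets $\partial U$, at a point outside $\widehat O_t$. Hence $\widehat O$ is $\ell$-filled.
\end{proof}

\subsection{Comparison Principle}
Call $\delta$ \emph{admissible} if $0<\delta\leq1$, or if $\delta=\nu=0$.

\begin{lemma}\label{CP}
For each admissible $\delta$ there are $r\in(0,\frac14]$ and $\Lambda\geq3$ with the following property. Let $B=B_R(x_0)$. Let $b,b'$ obey the same bounds as the forcings $f+a$, with $b+\delta\leq b'$ in $B$. Let $E$ be closed and $O$ open in $B\times[0,T)$. Assume:

$(a)$ $\dist(E_0,B\setminus O_0)\geq r$;

$(b)$ if $t>0$, $x\in E_t$, $y\in B\setminus O_t$ and $|x-y|<1$, then $E$ is a subflow for $b$ near $(x,t)$ and $O$ is a superflow for $b'$ near $(y,t)$.

\noindent Then every $x\in E_t\cap B_{R-\Lambda(1+t)}(x_0)$ belongs to $O_t$. If $\delta>0$ and $t\geq1$, then $B_{2r}(x)\subset O_t$.
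\end{lemma}

\begin{proof}
Take $x_0=0$ and first let $\delta>0$. Put $r=\delta/(3L+4)$. Choose a smooth $\rho(t)$ with $\rho(0)=r$, $0\leq\rho'\leq4r$ and $\rho=3r$ for $t\geq1$. Define
\[
\varphi(x,t)=\exp\big(\sqrt{1+|x|^2}+\Lambda t-R+1\big),\qquad
\Psi(x,y,t)=\frac{|x-y|^4}{\rho(t)^4}+\varphi(x,t).
\]
We claim that $\Psi\geq1$ on $\Sigma:=\{(x,y,t):x\in E_t,\ y\in B\setminus O_t\}$. Since $\varphi\leq\frac12$ on $B_{R-\Lambda(1+t)}$, the claim implies the lemma.

It holds at $t=0$ by $(a)$. Suppose it fails later. Let $G$ be smooth, with $G=0$ on $(-\infty,\frac12]$ and $G'>0$ on $(\frac12,\infty)$. Where $\Psi\leq1$ we have $|x|\leq R-1$ and $|x-y|\leq3r$. So for small $\eta>0$, the function $G(\Psi)+\eta/(T-t)$ attains its minimum over $\Sigma$ at a point with $t>0$ and $\Psi<1$. Assumption $(b)$ applies there.

If $\Psi\leq\frac12$ at this point, all derivatives of $G(\Psi)$ vanish there. The theorem on sums \cite[Theorem 8.3]{CIL} then gives $\eta/(T-t)^2\leq0$, which is false.

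So $\frac12<\Psi<1$. Inverting $G$, we find a smooth $k(t)$ with $k'<0$ such that
\[
\mathbf 1_E(x,t)-\mathbf 1_O(y,t)-\Psi(x,y,t)+k(t)
\]
has a local maximum at our point. Write $z=x-y$, $\xi=4|z|^2z/\rho^4$ and $p=\xi+D\varphi$. Note that $|D\varphi|+|D^2\varphi|\leq C\varphi$. The theorem on sums gives matrices $X,Y$ with
\[
Xh\cdot h-Yh'\cdot h'\leq12|z|^2\rho^{-4}|h-h'|^2+C\varphi\,(|h|^2+|h'|^2)
\]
for all $h,h'$, and
\begin{equation}\label{sum}
\Lambda\varphi-\frac{\rho'}{\rho}|z||\xi|\leq\nu\tr(P_1X-P_2Y)+C\varphi-(\delta-L|z|)|\xi| .
\end{equation}
Here $P_1$ and $P_2$ are the projections onto $p^\perp$ and $\xi^\perp$, or onto some hyperplane if the vector is zero. Thus $|P_1-P_2|\leq C\min\{1,\varphi/|\xi|\}$. Apply the matrix inequality to the columns of $P_1$ and $P_2$, and use $\rho'+L|z|\leq\delta$. We obtain
\[
\Lambda\varphi\leq C\varphi+C|z|^2\rho^{-4}\min\{1,\varphi^2/|\xi|^2\}.
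\]
If $\varphi\geq\frac14$, the last term is at most $Cr^{-2}\varphi$. If $\varphi<\frac14$, then $|z|^4\geq\rho^4/4$, and it is at most $C\varphi^2\rho^4/|z|^4\leq C\varphi$. Both cases are impossible when $\Lambda$ is a large multiple of $r^{-2}$.

If $\delta=\nu=0$, take $r=\frac14$ and $\rho=re^{-Lt}$. Then \eqref{sum} becomes $\Lambda\varphi\leq C\varphi$, which is again impossible for large $\Lambda$.
\end{proof}

We enlarge $\Lambda$ so that $\Lambda\geq4C_0+3$. Letting $R\to\infty$, we may also use the lemma in the whole space.

\begin{corollary}\label{cor}
Let $\delta$ be admissible.

$(1)$ Let $O$ be a superflow at force $f+\delta$ in $B_R(x)$ that contains $(K+B_2)\cap B_R(x)$ at all times. Then $E^f_t(K)\cap B_{R-\Lambda(1+t)}(x)\subset O_t$.

$(2)$ Let $\mathcal A$ be an increasing Borel property of closed sets that depends only on their part in $B_R(x)$. There is an event, determined by the medium in $B_{R+\Lambda(1+t)}(x)$, that contains $\{E^f_t(K)\in\mathcal A\}$ and is contained in $\{E^{f+2\delta}_t(K+\overline B_4)\in\mathcal A\}$.

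$(3)$ Let $E=E^f(\{y\cdot e\leq0\})$, $x\in E_t$ and $1\leq s\leq t$. Let $\mathcal C$ be the component of $x$ in $E_t\cap\overline B_{4\Lambda s}(x)$. Then $\mathcal C$ meets $E_{t-s}$. If $h\geq0$ and $y\cdot e\leq h$ on $\mathcal C\cap E_{t-s}$, then
\[
\mathcal C\cap B_{\Lambda s}(x)\subset E^{f+\delta}_s(\{y\cdot e\leq h+2\}).
\]
\end{corollary}

\begin{proof}
(1) is a special case of Lemma \ref{CP}.

(2) Let $U=B_{R+\Lambda(1+t)}(x)$ and
\[
a^U(\nn,y)=\min\Big\{L,\inf_{y'\in U}\big[a(\nn,y')+L|y-y'|\big]\Big\}.
\]
This medium equals $a$ in $U$. Take the event that $E^{f+\delta}_t(K+\overline B_2)\in\mathcal A$ in the medium $a^U$, and apply (1) twice.

(3) By (T), there is an arbitrarily small neighborhood $W$ of $\mathcal C$ whose boundary misses $E_t\cap\overline B_{4\Lambda s}(x)$. The same holds at all earlier and at slightly later times. So in the ball, $E\cap W$ is a subflow wherever $E$ is. At time $t-s$ it is contained in an arbitrarily small neighborhood of $\mathcal C\cap E_{t-s}$. Now (F2) gives the first assertion and Lemma \ref{CP} gives the second.
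\end{proof}

\section{The Head Speed}\label{S3}

\begin{definition}
Let $q(f,c,t)$ be the probability that $E^f_t(\{y\cdot e\leq0\})$ contains a point $y$ with $y\cdot e\geq ct$ and $\dist(y,\RR e)\leq t$. By \textbf{(A1)} it does not depend on $e$. The \emph{head speed} is
\[
c(f):=\inf\Big\{c>0:\ \liminf_{t\to\infty}q(f,c,t)=0\Big\}\in[0,C_0].
\]
The function $-u$ solves the equation with force $-f$ and medium $-a(-\nn,x)$. Let $c^*(f)$ be the head speed of this \emph{opposite phase}, and put
\[
v(f):=c(f)-c^*(f).
\]
\end{definition}

The function $c$ is nondecreasing and $c^*$ is nonincreasing. So $v$ is nondecreasing, and it is continuous exactly where both $c$ and $c^*$ are. We call $f$ \emph{regular} if $v$ is continuous at $f$, or if $\nu=0$. When $\nu=0$ we always take $\delta=0$.

A point $x$ is \emph{$(f,c_1,\sigma)$-fast} if $x\in E^f_\sigma(H(x,e,c_1\sigma))$ for some unit vector $e$.

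\begin{lemma}\label{fast}
Let $\delta$ be admissible and $c_1>c(f+3\delta)$. Along some sequence $\sigma\to\infty$, the existence of an $(f,c_1,\sigma)$-fast point in $B_\sigma$ implies an event that has probability $o(1)$ and is determined by the medium in $B_{C\Lambda\sigma}$.
\end{lemma}

\begin{proof}
Choose $0<\eta<1$ with $c_0:=c_1-4\eta>c(f+3\delta)$, and a sequence along which $q(f+3\delta,c_0,\sigma)\to0$. Approximate the pairs $(x,e)$ by pairs $(x_i,e_i)$ with $|x-x_i|\leq\eta\sigma/2$ and $|e-e_i|\leq\eta/(8\Lambda)$. Their number is bounded independently of $\sigma$.

Let $x$ be fast in direction $e$. Corollary \ref{cor}(1) in $B_{3\Lambda\sigma}(x)$ gives $x\in E^{f+\delta}_\sigma(H_i)$, where $H_i=H(x_i,e_i,(c_1-2\eta)\sigma)$. The point $x$ is at distance at least $c_0\sigma+4$ from $H_i$ and at most $\sigma$ from $x_i+\RR e_i$. By Corollary \ref{cor}(2), this implies a local event of probability at most $q(f+3\delta,c_0,\sigma)$. Take the union over $i$.
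\end{proof}

\begin{lemma}\label{upper}
Let $f$ be regular and $c'>c(f)$. On an event of probability at least $1-Ce^{-t/C}$, every subflow at force $f$ in $B_{c't}$ that is empty at time $0$ misses $B_{\sqrt d}$ up to time $t$. The constant $C$ does not depend on $t$.
\end{lemma}

\begin{proof}
Choose an admissible $\delta$ and $c_1$ with $c(f+4\delta)<c_1<c'$. Here ``fast'' means $(f+\delta,c_1,\sigma)$-fast, with $\sigma$ a large term of the sequence in Lemma \ref{fast}.

Suppose $x_0\in E_{t_0}\cap B_{\sqrt d}$ and $t_0\leq t$. As long as $\overline B_{3\Lambda\sigma}(x_k)\subset B_{c't}$, put $t_{k+1}=\max\{t_k-\sigma,0\}$ and let $x_{k+1}$ be a point of $E_{t_{k+1}}\cap\overline B_{3\Lambda\sigma}(x_k)$ closest to the origin. It exists by (F2). Since $E_0$ is empty, we stop after $n\leq t/\sigma+1$ steps, with $|x_n|\geq c't-3\Lambda\sigma$.

Suppose $|x_k|\geq9\Lambda^2\sigma^2$ and $|x_{k+1}|\geq|x_k|+c_1\sigma+2$. With $e=-x_k/|x_k|$ we then have
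\[
E_{t_{k+1}}\cap B_{3\Lambda\sigma}(x_k)\subset H(x_k,e,c_1\sigma+1).
\]
By Lemma \ref{CP}, $x_k$ is fast.

Tile space by cubes of diameter $\sigma$. Let $N$ be the number of distinct cubes that contain a fast $x_k$. The intervals $[|x_k|,|x_{k+1}|]$ cover $[|x_0|,|x_n|]$, and those that start from one cube cover a length at most $4\Lambda\sigma$. Hence
\[
c't\leq n(c_1\sigma+2)+4\Lambda\sigma N+C\Lambda^2\sigma^2 .
\]
For large $\sigma$ and then large $t$, this forces $N\geq\eta t/\sigma$, with $\eta>0$ independent of $\sigma$.

There are at most $C_1^{t/\sigma}$ choices of the sequence of cubes and of the $N$ marked ones. Among the marked cubes, at least $N/C_1$ have independent local events from Lemma \ref{fast}. Here $C_1$ is independent of $\sigma$. Fixing $\sigma$ so that these events are sufficiently unlikely gives the estimate.
\end{proof}

\section{Auxiliary Lemma for Gluing Lemmas: Straight Fingers}\label{S4}

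\begin{notation}\label{not}
In Sections \ref{S4} and \ref{S5}, $f$ is regular and $c:=c(f)>0$. Fix a unit vector $e$ and $0<\alpha<\frac1{10}\min\{1,c\}$. Choose an admissible $\delta$ such that the forces $f_j:=f-(6-j)\delta$ satisfy $c(f_0)>c-\alpha^2$. By the definition of the head speed, there is $\beta_0>0$ with
\begin{equation}\label{beta}
q(f_0,c-\alpha^2,t)\geq\beta_0\qquad\text{for all large }t .
\end{equation}
For $0<\theta<1$ and $|w|=1$, let $\mathcal F(x,w,s)$ be the event that $E^{f_3}_s\big(H(x,e,(c-2\alpha)s)\big)$ contains a continuum within Hausdorff distance $\theta s$ of the segment $[x-\frac c4sw,\,x]$.
\end{notation}

\begin{lemma}\label{finger}
For every $\theta\in(0,1)$,
\[
\limsup_{s\to\infty}\ \sup_{|w|=1}\PP[\mathcal F(0,w,s)]=1 .
\]
\end{lemma}

\begin{proof}
Suppose these probabilities are at most $1-\beta$ for all $w$ and all large $s$, where $\beta>0$. Define $\mathcal F'(x,w,s)$ in the same way as $\mathcal F$, but with force $f_1$ and half-space $H(x,e,(c-2\alpha)s+4)$. By Corollary \ref{cor}(2), it implies an event of probability at most $1-\beta$ that is determined by the medium in $B_{3\Lambda s}(x)$.

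\medskip
STEP 1: An unlikely event. For $j\geq1$ and $T>0$, fix a net of mesh $8^{-j}T$ in $B_{6\Lambda T}$ and a net of mesh $8^{-j}$ in the unit sphere. Let $X_j(T)$ be the event that, for some $x$ and $w$ in these nets, all the events
\[
\mathcal F'(x+10\Lambda lsw,\,w,\,s),\qquad m\leq l<2m,\quad s=2^{-i}T,\quad j\leq i\leq2j,\quad i\text{ even},
\]
occur. For fixed $x,w$ and large $T$, the corresponding balls are at mutual distance at least $1$. Hence
\begin{equation}\label{Xj}
\PP[X_j(T)]\leq C\,64^{dj}(1-\beta)^{mj/2}\qquad\text{for }T\geq T(j).
\end{equation}
Fix $m$ so large that the right side, summed over $j\geq1$, is less than $\beta_0/3$.

\medskip
STEP 2: A backward chain. Let $E=E^{f_0}(\{y\cdot e\leq0\})$ and let $n$ be a power of $2$. By \eqref{beta}, \eqref{Xj} and Lemma \ref{fast}, we can choose $\sigma\geq n$ and a medium such that, with $T=n\sigma$:
\begin{itemize}
\item $E_T$ contains a point $x_*\in B_{\Lambda T}$ with $x_*\cdot e\geq(c-\alpha^2)T$;
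\item $B_{6\Lambda T}$ contains no $(f_1,c+\alpha^2,\sigma)$-fast point;
\item none of $X_1(T),\dots,X_n(T)$ occurs.
\end{itemize}

Let $x\in E_t$ with $x\cdot e\geq0$, and let $1\leq s\leq t$. Denote by $\mathcal C(x,t,s)$ the component in Corollary \ref{cor}(3), and let $x^{(s)}$ maximize $y\cdot e$ over $\mathcal C(x,t,s)\cap E_{t-s}$. Since the component is connected and $E_0=\{y\cdot e\leq0\}$, we have $x^{(s)}\cdot e\geq0$. The corollary gives
\begin{equation}\label{dom}
\mathcal C(x,t,s)\cap B_{\Lambda s}(x)\subset E^{f_1}_s\big(\{y\cdot e\leq x^{(s)}\cdot e+2\}\big).
\end{equation}

Call $(x,t)$ \emph{leading} if $(x-x^{(s)})\cdot e\geq(c-\alpha)s$ for every positive multiple $s\leq t$ of $\sigma$. Start from $(x_*,T)$. From a leading pair, step to $(x^{(\sigma)},t-\sigma)$. From any other pair, step to $(x^{(s)},t-s)$, with an $s$ that violates the inequality. Stop at time $0$.

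By \eqref{dom} and the absence of fast points, a step from a leading pair lowers $x\cdot e$ by at most $(c+\alpha^2)\sigma+2\leq(c+2\alpha^2)\sigma$. Let $T'$ be the total duration of these steps. Then
\[
(c-\alpha^2)T\leq(c+2\alpha^2)T'+(c-\alpha)(T-T'),
\]
so $T'\geq T/2$.

\medskip
STEP 3: A tangent. Interpolate the chain linearly and divide space and time by $T$. Let $n\to\infty$ along a subsequence. The chains converge uniformly to a $4\Lambda$-Lipschitz path $\gamma:[0,1]\to\RR^d$. The sets of leading times converge in Hausdorff distance to a closed set $\mathcal T$ of measure at least $\frac12$.

We have $\gamma'\cdot e\leq c+2\alpha^2$ almost everywhere and $\int_0^1\gamma'\cdot e\geq c-\alpha^2$. So $\gamma'\cdot e\geq c-\alpha$ outside a set of measure at most $3\alpha<\frac12$. Choose a density point $t^*\in(0,1)$ of $\mathcal T$ at which $\gamma$ is differentiable and this inequality holds. Put $w=\gamma'(t^*)/|\gamma'(t^*)|$.

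Let $s=2^{-i}T$, which is a multiple of $\sigma$ for large $n$. Below, $o(s)$ refers to letting first $n\to\infty$ and then $i\to\infty$. Consider times within any fixed multiple of $s$ from $t^*T$. By differentiability, the chain stays within $o(s)$ of the tangent motion. By density, every such time is within $o(s)$ of a leading time. In particular every step has duration $o(s)$. The two ends of a step starting at time $t$ are therefore joined in $E_t$ by a continuum of diameter $o(s)$.

Let $m\leq l<2m$. There is a leading pair $(x,t)$ on the chain with
\[
|x-T\gamma(t^*)-10\Lambda lsw|=o(s).
\]
Join the continua of the steps that follow it, for a total duration $cs/(4|\gamma'(t^*)|)+o(s)$. This gives a continuum in $E_t$ that contains $x$ and is within Hausdorff distance $o(s)$ of $[x-\frac c4sw,x]$. It lies in $B_{\Lambda s}(x)$, and hence in $\mathcal C(x,t,s)$. Since $(x,t)$ is leading, \eqref{dom} shows that it lies in
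\[
E^{f_1}_s\big(H(x,e,(c-\alpha)s-2)\big).
\]

For $j\leq i\leq2j$, replacing $T\gamma(t^*)$ and $w$ by the nearest net points causes a further error $O(8^{-j}T)=o(s)$. So for a large fixed $j$, the event $X_j(T)$ occurs for all large $n$ in our subsequence. This contradicts the choice of the media.
\end{proof}

\section{Gluing Lemmas: from Fingers to Fronts}\label{S5}

We distinguish two cases.

\textbf{Case 1:} $d=2$.

\textbf{Case 2:} $\nu>0$, \textbf{(A4)} holds and $f>-\inf a$. Here we take $\delta>0$ so small that $f_0>-\inf a$.

\begin{definition}
A superflow is \emph{solid} if it is a nondecreasing superflow at force $f$ and, in Case 1, is $s$-filled. The pair $(x,e)$ is \emph{filling} if every solid superflow in $B_{4\Lambda s}(x)$ with
\[
O_0\supset H(x,e,(c-3\alpha)s)\cap B_{4\Lambda s}(x)
\]
satisfies $O_{(1+\alpha)s}\supset B_{\theta s}(x)$.
\end{definition}

\begin{lemma}\label{glue}
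In both cases, for every sufficiently small $\theta$ there are arbitrarily large $s$ such that $(0,e)$ is filling on an event of probability greater than $1-\theta^{d+1}$.
\end{lemma}

The smallness of $\theta$ may depend on $\alpha$ and $\delta$. For fixed $\theta$, we let $s\to\infty$ along a sequence from Lemma \ref{finger}, so that $\PP[\mathcal F(0,w,s)]\to1$ with $w=w(s)$.

\subsection{Gluing in the plane}

\begin{proof}[Proof of Case 1]
Use orthonormal coordinates $(y_1,y_2)$ in which $w=(0,1)$. Let $D=B_{\alpha s/4}$, and let $O$ be as in the definition of a filling pair.

\medskip
STEP 1: Two fingers. Put $x_\pm=(\pm4\theta s,\alpha s/2)$. Both events $\mathcal F(x_\pm,w,s)$ occur with probability $1-o(1)$. Their half-planes, enlarged by $2$, lie in $H(0,e,(c-3\alpha)s)$. By Corollary \ref{cor}(1), the two continua lie in the open set $O_s$. So $O_s$ contains simple polygonal crosscuts $\gamma_\pm$ of $D$, running from top to bottom in the strips $\{|y_1\mp4\theta s|<2\theta s\}$.

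\medskip
STEP 2: A finger acts as a half-plane. Let $W$ be the component of $D\setminus\gamma_-$ to the left of $\gamma_-$, and put
\[
O'_t:=(O_{s+t}\cap D)\cup W .
\]
The boundary of $W$ in $D$ lies in $O_{s+t}$ for all $t\geq0$. So near any point outside $O'$, the set $O'$ agrees with $O$. Hence $O'$ is a superflow in $D$, and it contains $D\cap\{y_1\leq-6\theta s\}$.

Let $K=\{y_1\leq-7\theta s\}$ and $\tau=28\theta s/c$. For small $\theta$, Corollary \ref{cor}(1) gives
\begin{equation}\label{side}
E^{f_2}_\tau(K+\overline B_4)\cap B_{\alpha s/5}\subset O_{s+\tau}\cup W .
\end{equation}

\medskip
STEP 3: Side branches. By \eqref{beta} and \textbf{(A1)}, for each $h\in\RR$ the set $E^{f_0}_\tau(K)$ meets
\[
\{y_1\geq7\theta s,\ |y_2-h|\leq\tau\}
\]
with probability at least $\beta_0$. By (F2), this event concerns only a ball of radius $C\Lambda\tau$. Apply Corollary \ref{cor}(2) to values of $h$ in $[\alpha s/20,\alpha s/10]$ spaced by a large multiple of $\Lambda\tau$. We obtain at least $\eta/\theta$ independent trials, with $\eta>0$ independent of $\theta$. Do the same in the reflected interval.

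With probability at least $1-2(1-\beta_0)^{\eta/\theta}$, there is a success in each interval. By Corollary \ref{cor}(3), the left side of \eqref{side} then contains two continua from $K+\overline B_4$ to $\{y_1\geq7\theta s\}$. One lies in $\{y_2>2\theta s\}$ and the other in $\{y_2<-2\theta s\}$. Approximate them by paths in the open set $O'_\tau$. After its last visit to $\gamma_-$, each path lies in $O_{s+\tau}$, and it crosses $\gamma_+$.

These two paths and two pieces of $\gamma_\pm$ form a closed curve in $O_{s+\tau}\cap D$. Its four arcs lie above, to the right of, below and to the left of $B_{\theta s}$, so it winds around this ball. Since $O$ is $s$-filled and $\tau\leq\alpha s$, we get $B_{\theta s}\subset O_{(1+\alpha)s}$.

The probability of failure is at most $o(1)+2(1-\beta_0)^{\eta/\theta}$. This is less than $\theta^3$ for small $\theta$ and large $s$.
\end{proof}

\subsection{Gluing in Poisson media}

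\begin{proof}[Proof of Case 2]
For $j=3,4,5$, let $E^j$ and $O^j$ be the held flows at force $f_j$ from $H(0,e,(c-2\alpha)s-2(j-3))$. By Lemma \ref{CP},
\begin{equation}\label{sep}
E^j_t+B_{2r}\subset O^{j+1}_t\qquad(t\geq1,\ j=3,4).
\end{equation}
Let $R_0$ be given by (F3) for the force $f_0$. Put $m=\lceil(R_0+\sqrt d)/r\rceil$ and $R=2d+2m(mr+\Lambda)$.

A \emph{site} is a point of $\ZZ^d\cap B_{3\theta s}$. A set \emph{hits} the site $z$ if it meets $\overline B_{\sqrt d}(z)$. The site is \emph{clear} if $B_{R+1}(z)$ contains no Poisson point. In that case $a$ is constant and equal to its maximum in $B_R(z)$. Let $\mathcal N$ be the event that $E^4_s$ hits a clear site.

\medskip
STEP 1: On $\mathcal N$, the pair $(0,e)$ is filling. Let $z$ be a clear site hit by $E^4_s$. We claim that
\[
\big(E^4_{s+k}\cap B_{R-2k(mr+\Lambda)}(z)\big)+B_{(k+1)r}\subset O^5_{s+k}\qquad(0\leq k\leq m).
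\]
For $k=0$ this follows from \eqref{sep}. Assume it for some $k$ and let $|h|\leq kr$. The translate $E^4+h$ is a subflow for the forcing $f_4+a(\nn,x-h)$, which is at most $f_5+a-\delta$ in $B_R(z)$. In the ball of radius $R-2k(mr+\Lambda)-mr$ about $z$, it is at distance at least $r$ from the complement of $O^5_{s+k}$. By Lemma \ref{CP}, one unit of time later this distance is at least $2r$, in a ball whose radius is smaller by $2\Lambda$. Taking all $h$ gives the claim for $k+1$.

So $O^5_{s+m}\supset B_{R_0}(z)$. By (F3), $O^5_{(1+\alpha)s}\supset B_{\theta s}$ if $\theta$ is small and $s$ is large. Corollary \ref{cor}(1) now shows that $(0,e)$ is filling.

Let $\mathcal A$ be the event that $E^3_s$ meets $\overline B_{\theta s}$. We know that $\PP[\mathcal A]\to1$. It remains to prove that $\PP[\mathcal A\setminus\mathcal N]\to0$.

\medskip
STEP 2: Many sites are entered quickly. Let $T(z)$ be the first time at which $E^3$ hits $z$. Put $R'=R+3+2d$ and $T_0=4R'/\theta$. Call $z$ \emph{fresh} if $T(z)\leq s$ and $E^3_{T(z)-T_0}$ misses $\overline B_{R+3}(z)$. By (F2), $T(z)\geq T_0+1$ for every site when $s$ is large.

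Let $n=\lfloor\theta s/R'\rfloor$, and let $\tau_k$ be the first time at which $E^3$ meets $\overline B_{2\theta s-kR'}$. By (F2), the first contact is on the boundary sphere. On $\mathcal A$ we have $\tau_n\leq s$. So $\tau_{k+1}-\tau_k\leq2s/n<T_0$ for at least $n/2$ values of $k$. For each of them, a site nearest to a contact point at time $\tau_{k+1}$ is fresh. These sites are distinct. Hence there are at least $n/2$ fresh sites on $\mathcal A$.

\medskip
STEP 3: Counting. For a Poisson configuration $\Pi$, let $\Pi^z$ be obtained by deleting the points in $B_{R+1}(z)$. If there are clear sites, let $\zeta(\Pi)$ be the one with the smallest $T$, ties being broken lexicographically. Put $R''=R+2+2d+\Lambda(1+T_0)$.

\textbf{Claim:} If $\Pi\notin\mathcal N$ and $z$ is fresh for $\Pi$, then $|\zeta(\Pi^z)-z|\leq2R''$.

Let $t_0=T(z,\Pi)-T_0$. Deleting points enlarges $E^3$, and it changes $a$ only in $B_{R+2}(z)$. Until the new flow meets $\overline B_{R+2}(z)$, it is a subflow for the old forcing, and so it equals the old flow by (F1). The old flow misses $\overline B_{R+3}(z)$ up to time $t_0$, and (F2) excludes a jump. So the two flows agree at time $t_0$.

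In $\Pi^z$, the site $z$ is clear and is hit by time $t_0+T_0$. Hence so is $\zeta:=\zeta(\Pi^z)$. Suppose $|\zeta-z|>2R''$. Then $\zeta$ is clear for $\Pi$ too, and the two media agree in $B_{R''}(\zeta)$. In this ball, compare $E^3(\Pi^z)$ with $O^4(\Pi)$ from time $t_0$ on, using \eqref{sep} and Lemma \ref{CP}. We find that $E^4_s(\Pi)$ hits $\zeta$. So $\Pi\in\mathcal N$, and the Claim is proved.

The law of $\Pi^z$ is the law of $\Pi$ conditioned on $z$ being clear. Let $p_0>0$ be the probability of this condition. Then
\[
\frac n2\,\PP[\mathcal A\setminus\mathcal N]\leq\sum_z\PP[z\text{ fresh},\ \Pi\notin\mathcal N]\leq\frac1{p_0}\sum_z\PP\big[|\zeta(\Pi)-z|\leq2R''\big]\leq\frac{(4R''+1)^d}{p_0}.
\]
The right side does not depend on $s$, while $n\to\infty$.
\end{proof}

\section{Homogenization}\label{S6}

\subsection{Growth of a ball}

\begin{lemma}\label{lower}
In Case 1 or Case 2, let $f$ be regular and $0<c'<c(f)$. Almost surely the following holds for all large $n$. Let $O$ be a nondecreasing superflow at force $f$ in $\RR^d$, which in Case 1 is $n^{1/4}$-filled. If $y,z\in B_n$ and $O_0\supset B_{n^{1/4}}(y)$, then
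\[
z\in O_t\qquad\text{for }t\geq\frac{|z-y|}{c'}+n^{1/4}.
\]
\end{lemma}

\begin{proof}
Use Notation \ref{not} with $\alpha$ small, and take $\theta\leq\alpha$ and $s$ from Lemma \ref{glue}. Put
\[
\rho=\frac{32\Lambda^2s}{\alpha},\qquad M=\lceil1/\alpha\rceil,\qquad \tau=\frac{(1+\alpha)M\rho}{c-5\alpha}.
\]
Call $x$ \emph{good} if every solid superflow in $B_{2M\rho}(x)$ that contains $B_\rho(x)$ at time $0$ contains $B_{M\rho}(x)$ at time $\tau$.

\medskip
STEP 1: Good points are likely. Cover $B_{(M+1)\rho}\setminus B_\rho$ by balls $B_{\theta s}(x_i)$ centered in this annulus. We need at most $C_1\theta^{-d}$ of them, with $C_1$ independent of $\theta$ and $s$. By Lemma \ref{glue} and \textbf{(A1)}, all the pairs $(x_i,x_i/|x_i|)$ are filling on an event of probability greater than $1-C_1\theta$.

On this event let $O_t\supset B_R$, where $\rho\leq R\leq M\rho$. If $|x_i|\leq R+(c-4\alpha)s$, the choice of $\rho$ gives
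\[
H\big(x_i,x_i/|x_i|,(c-3\alpha)s\big)\cap B_{4\Lambda s}(x_i)\subset B_R .
\]
So $O_{t+(1+\alpha)s}\supset B_{R+(c-5\alpha)s}$. Iterating, we see that $0$ is good.

Goodness of $0$ depends only on the medium in $\overline B_{2M\rho}$. Take a compact subset of our event with probability greater than $1-C_1\theta$, and add all media that agree in this ball with one of its elements. This is a closed local event on which $0$ is good. Call a site of $\rho\ZZ^d$ \emph{bad} if the translate of this event fails.

\medskip
STEP 2: Bad sites are sparse. Call two sites $*$-adjacent if their $\ell^\infty$ distance is $\rho$. At most $C^k$ $*$-connected sets of $k$ sites contain a given site. For each of them, the probability of having more than $\alpha^2k$ bad sites is at most $2^k(C_1\theta)^{\alpha^2k/(CM)^d}$. Fix $\theta$ small. By the Borel-Cantelli lemma, almost surely for large $n$, every $*$-connected set of $k\geq(\log n)^2$ sites that meets $B_{2n}$ has at most $\alpha^2k$ bad sites.

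Let $\pi$ be a shortest nearest-neighbor lattice path between the sites closest to $y$ and $z$, staying within $C\rho$ of the segment $[y,z]$. Let $N$ be the total size of the bad $*$-clusters that meet $\pi$. Applying the last bound to the union of $\pi$ and these clusters, we get
\[
N\leq C\alpha^2|z-y|/\rho+C(\log n)^2 .
\]
Each single cluster has fewer than $(\log n)^2$ sites.

\medskip
STEP 3: Propagation. Call a site $x$ \emph{seeded} once $O$ contains $B_\rho(x)$. A seeded good site seeds all sites within distance $(M-1)\rho$ in time $\tau$. So a stretch of $\pi$ without bad sites is crossed in jumps of duration $\tau$. All but the last of them advance at least $(M-C)\rho$ along the segment.

In Case 2, a seeded bad site seeds its neighbors in time $C\tau$, by (F3).

In Case 1, each bad cluster is surrounded by a nearest-neighbor circuit of good sites that are $*$-adjacent to it \cite[Chapter 2]{Ke}. These circuits have total length at most $CN$. We follow them to bypass the parts of $\pi$ that they enclose. A circuit around the start of $\pi$ is seeded at time $0$. If a circuit surrounds the end of $\pi$, we seed all of it. The polygon through its sites then lies in $O$, and so does its interior, because $O$ is $n^{1/4}$-filled.

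In both cases $z$ is reached by the time
\[
\tau\Big(\frac{|z-y|}{(M-C)\rho}+CN+C\Big)\leq(1+C\alpha)\frac{|z-y|}{c}+C\tau(\log n)^2,
\]
with $C$ independent of $\alpha$. Choosing $\alpha$ small at the start proves the lemma.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}\label{final}

\begin{proof}
Let $f$ be regular, and write $c=c(f)$ and $c^*=c^*(f)$. Choose regular forces $f^k<f$ with $f^k\to f$, or $f^k=f$ if $\nu=0$. Then $c(f^k)\to c$.

We work on the following event of probability one, for both phases and for all these forces. The conclusion of Lemma \ref{upper} holds for each rational speed above the head speed, all large integers $t$ and all centers in $\ZZ^d\cap B_{t^2}$. The conclusion of Lemma \ref{lower}, whenever it applies, holds for each positive rational speed below the head speed. This event does not depend on $g$.

\medskip
STEP 1: The head bounds. Suppose $g<\lambda$ on $\overline B_{ct}(x)$. The rescaled set $\{u^\ep\geq\lambda\}$ is a subflow that is initially empty in a slightly larger ball. By Lemma \ref{upper}, $u^\ep<\lambda$ in a fixed neighborhood of $(x,t)$ for small $\ep$. The same argument applies to $-u^\ep$. In terms of the half-relaxed limits,
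\begin{equation}\label{heads}
\min_{\overline B_{c^*t}(x)}g\leq\liminf\nolimits_*u^\ep(x,t)\leq\limsup\nolimits^*u^\ep(x,t)\leq\max_{\overline B_{ct}(x)}g .
\end{equation}
The same bounds hold for $\mathcal H_\ep u^\ep$.

\medskip
STEP 2: $\min\{c,c^*\}=0$. In Case 2 the opposite phase has negative forcing, so a stationary plane stops it and $c^*=0$.

In Case 1, suppose that $c_1:=c(f^k)$ and $c^*$ are both positive. Let $K$ and $K^*$ be closed discs of radius $n^{1/4}$, centered at $\pm ne/2$. Consider the held flow from $K$ at force $f^k$, and the held flow of the opposite phase from $K^*$ at force $f$. Let $t=\vartheta n$, where
\[
\frac1{c_1+c^*}<\vartheta<\frac1{\max\{c_1,c^*\}} .
\]
By Lemma \ref{upper}, for large $n$ neither flow comes within distance $3$ of the other's initial disc up to time $t+1$. Apply Lemma \ref{CP} to the first flow and the complement of the second. It shows that the two flows are disjoint at time $t$.

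Now fill both open flows as in Lemma \ref{fill}, with $\ell=n^{1/4}$. By Lemma \ref{lower}, at time $t$ the two filled sets contain a common square whose side is proportional to $n$. So the complement of the first open flow contains no continuum that crosses the square from left to right. By planar duality, the first flow contains a path that crosses it from top to bottom. This path lies in the complement of the second flow. But all components of that complement that meet the square have diameter less than $\ell$. This is a contradiction.

\medskip
STEP 3: The limit. If $v(f)=0$, then $c=c^*=0$ by Step 2, and \eqref{heads} gives $u^\ep\to g$. By symmetry it remains to treat $v(f)=c>0$ and $c^*=0$. In this case
\[
\overline u(x,t)=\max_{\overline B_{ct}(x)}g .
\]
In view of \eqref{heads}, only the lower bound for $t>0$ is missing.

Let $\lambda<\overline u(x,t)$. Choose $y$ and $k$ with $g(y)>\lambda$ and $|x-y|<c(f^k)t$. Since $c^*=0$, \eqref{heads} gives $\eta>0$ such that $u^\ep>\lambda$ on $B_{2\eta}(y)\times[0,t+1]$ for small $\ep$. Let $O=O^{f^k}(\overline B_{\eta/\ep}(y/\ep))$. By Corollary \ref{cor}(1),
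\[
\ep\,O_{t'/\ep}\subset\{u^\ep(\cdot,t')>\lambda\}\qquad(t'<t+1).
\]
Apply Lemma \ref{lower} with $n$ of order $1/\ep$. In Case 2 apply it to $O$. In Case 1 apply it to the flow $\widehat O$ of Lemma \ref{fill}, with $\ell=n^{1/4}<\ep^{-1/2}$. For small $\ep$, in a fixed neighborhood of $(x,t)$, we obtain $u^\ep>\lambda$ in Case 2 and $\mathcal H_\ep u^\ep>\lambda$ in Case 1.

So both half-relaxed limits equal $\overline u$, and the convergence is locally uniform. Finally, $v$ is monotone, so all but countably many forces are regular. In Case 2, $c>0$ by (F3).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} S. Armstrong and P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions}, J. Eur. Math. Soc. 20 (2018).
\bibitem{ATY} S. Armstrong, H. V. Tran and Y. Yu, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension}, J. Differential Equations 261 (2016).
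\bibitem{BSS} G. Barles, H. M. Soner and P. E. Souganidis, \emph{Front propagation and phase field theory}, SIAM J. Control Optim. 31 (1993).
\bibitem{BHT} O. Blondel, M. Hil\'ario and A. Teixeira, \emph{Random walks on dynamical random environments with nonuniform mixing}, Ann. Probab. 48 (2020).
\bibitem{BT} T. Bodineau and A. Teixeira, \emph{Interface motion in random media}, Comm. Math. Phys. 334 (2015).
\bibitem{CM} L. Caffarelli and R. Monneau, \emph{Counter-example in three dimension and homogenization of geometric motions in two dimension}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{CLS} P. Cardaliaguet, P.-L. Lions and P. E. Souganidis, \emph{A discussion about the homogenization of moving interfaces}, J. Math. Pures Appl. 91 (2009).
\bibitem{CS} P. Cardaliaguet and P. E. Souganidis, \emph{Homogenization and enhancement of the G-equation in random environments}, Comm. Pure Appl. Math. 66 (2013).
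\bibitem{CST} A. Ciomaga, P. E. Souganidis and H. V. Tran, \emph{Stochastic homogenization of interfaces moving with changing sign velocity}, J. Differential Equations 258 (2015).
\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{DKY} N. Dirr, G. Karali and N. K. Yip, \emph{Pulsating wave for mean curvature flow in inhomogeneous medium}, European J. Appl. Math. 19 (2008).
\bibitem{F} W. M. Feldman, \emph{Mean curvature flow with positive random forcing in 2-d}, preprint.
\bibitem{FI1} J. Fischer and J. Ingmanns, \emph{Quantitative homogenization of forced geometric motions through random fields of obstacles}, arXiv:2603.12179.
\bibitem{FI2} J. Fischer and J. Ingmanns, \emph{A sufficient criterion for ballistic behavior of forced geometric motions in random environment}, arXiv:2611.32724.
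\bibitem{G} H. Gao, \emph{Random homogenization of coercive Hamilton-Jacobi equations in 1d}, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem{GK} H. Gao and I. Kim, \emph{Head and tail speeds of mean curvature flow with forcing}, Arch. Ration. Mech. Anal. 235 (2020).
\bibitem{Gi} Y. Giga, \emph{Surface Evolution Equations: A Level Set Approach}, Birkh\"auser, 2006.
\bibitem{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato, \emph{Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991).
\bibitem{I} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{K} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. 4 (1963).
\bibitem{Ke} H. Kesten, \emph{Percolation Theory for Mathematicians}, Birkh\"auser, 1982.
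\bibitem{LS} P.-L. Lions and P. E. Souganidis, \emph{Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).
\bibitem{RT} F. Rezakhanlou and J. E. Tarver, \emph{Homogenization for stochastic Hamilton-Jacobi equations}, Arch. Ration. Mech. Anal. 151 (2000).
\bibitem{S} P. E. Souganidis, \emph{Stochastic homogenization of Hamilton-Jacobi equations and some applications}, Asymptot. Anal. 20 (1999).
\bibitem{Z} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample}, Comm. Pure Appl. Math. 70 (2017).
\end{thebibliography}

\end{document}
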